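\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\F}{\mathbb{F}}

\title{The Erd\H{o}s--Rogers problem for odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-0.5in}

\begin{abstract}
For every $\ell$ and every graph $F$ with no odd cycle of length at most $2\ell+1$, we construct $n$-vertex graphs with no such cycle in which every set of $n^{\ell/(\ell+1)+o(1)}$ vertices contains an induced copy of $F$. The exponent is optimal whenever $F$ has an edge, so the Erd\H{o}s--Rogers function $f_{F,C_{2\ell+1}}(n)$ has the same exponent for all these graphs $F$. The cycle length may also grow with $n$. Taking $F$ to be an edge, we obtain $r(C_{2\ell+1},t)=t^{1+(1+o(1))/\ell}$ uniformly for $\ell\le(\log t)^{1/6}$. For fixed $\ell$, this is the exponent predicted by Conlon, Mattheus, Mubayi and Verstra\"ete.
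\end{abstract}

\section{Introduction}

Given graphs $F$ and $H$, the \emph{Erd\H{o}s--Rogers function} $f_{F,H}(n)$ is the largest $m$ such that every $H$-free graph on $n$ vertices has $m$ vertices spanning no copy of $F$. It was first studied, for cliques, in~\cite{ER}. When $F$ is a single edge, it is essentially the inverse of the Ramsey number $r(H,t)$, the least order that forces an $H$-free graph to have $t$ independent vertices. The exponent of $r(H,t)$ is now known for every clique $H$, by work of Mattheus and Verstra\"ete~\cite{MaV} and of Brada\v{c}~\cite{Br}. Our subject is the case in which $H$ is an odd cycle.

Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS} proved that
\begin{equation}\label{upper}
r(C_{2\ell+1},t)=O(\ell\, t^{1+1/\ell}),
\end{equation}
with an absolute implied constant. For fixed $\ell$, a factor $(\log t)^{1/\ell}$ was later saved in~\cite{LZ,Su}. Thus every $C_{2\ell+1}$-free graph on $n$ vertices has an independent set of order $\Omega(n^{\ell/(\ell+1)})$. We show that this exponent cannot be raised, even if we replace independence by the much weaker demand that the set contain no induced copy of some complicated graph $F$.

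\medskip

{\bf Main result.} The \emph{odd girth} of a graph is the length of its shortest odd cycle, and is infinite for bipartite graphs. Logarithms are natural unless a base is shown.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\ell\ge1$ and $n\ge16$, and let $F$ be a graph on $k$ vertices with odd girth greater than $2\ell+1$. Then there is an $n$-vertex graph with odd girth greater than $2\ell+1$ in which every set of more than
\[
n^{\frac{\ell}{\ell+1}}\exp\left(Ck^{1/3}(\ell\log n\log\log n)^{2/3}\right)
\]
vertices contains an induced copy of $F$.
\end{theorem}

The hypothesis on $F$ is clearly necessary.

\medskip

{\bf Erd\H{o}s--Rogers functions.} Mubayi and Verstra\"ete~\cite{MV2} proved that $f_{F,K_3}(n)=n^{1/2+o(1)}$ for every triangle-free graph $F$ with an edge. For $K_4$, on the other hand, the exponent depends on $F$. It equals $1/3$ when $F$ is an edge~\cite{MaV}, while Gishboliner, Janzer and Sudakov~\cite{GJS} found triangle-free graphs $F$ for which it is arbitrarily close to $1/2$. Theorem~\ref{main} shows that all odd cycles behave like the triangle.

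\begin{theorem}\label{rogers}
Fix $\ell\ge1$ and a graph $F$ with at least one edge and odd girth greater than $2\ell+1$. Then
\[
f_{F,C_{2\ell+1}}(n)=n^{\frac{\ell}{\ell+1}+o(1)}.
\]
Moreover, as $r\to\infty$, the smallest graph of odd girth greater than $2\ell+1$ in which every $r$-colouring of the vertices gives a monochromatic induced copy of $F$ has $r^{\ell+1+o(1)}$ vertices.
\end{theorem}

\medskip

{\bf Cycle-complete Ramsey numbers.} Random constructions~\cite{BK,Sp} show that the exponent of $r(C_{2\ell+1},t)$ is at least $1+1/(2\ell-1)$, which meets~\eqref{upper} only for the triangle. Mubayi and Verstra\"ete~\cite{MV1} raised it for $C_5$ and $C_7$, and Conlon, Mattheus, Mubayi and Verstra\"ete~\cite{CMMV} went further, reaching $10/7$ and $5/4$, respectively. For longer odd cycles, a small polynomial gain was obtained by Campos, Jenssen, Michelen, Pfender and Sahasrabudhe~\cite{CJMPS}. It was shown in~\cite{CMMV} that a conjecture on unbalanced bipartite graphs of large girth would give exponents approaching $1+1/\ell$ along a sequence of values of $t$, and this was proposed there as the true exponent. The case $F=K_2$ of Theorem~\ref{main} confirms the prediction unconditionally and extends it to cycles of growing length.

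\begin{theorem}\label{ramsey}
There is an absolute constant $C'$ such that, for all $\ell\ge1$ and $t\ge16$,
\[
r(C_{2\ell+1},t)\ge t^{1+1/\ell}\exp\left(-C'(\ell\log t\log\log t)^{2/3}\right).
\]
In particular, $r(C_{2\ell+1},t)=t^{1+(1+o(1))/\ell}$ whenever $\ell^5=o(\log t/(\log\log t)^2)$.
\end{theorem}

\medskip

{\bf The method.} As in~\cite{CMMV,MaV,MV2}, we place a graph on each line of a geometry. Our geometry is a vector space with a few parallel classes of lines, so it has many short cycles. We destroy the cycles that use some direction exactly once by a quadratic condition, in the spirit of Behrend~\cite{Be} and Erd\H{o}s, Frankl and R\"odl~\cite{EFR}. The other short odd cycles are excluded by putting the same Cayley graph of large odd girth on all lines of a given direction.

This leaves no room for independent random choices on the lines, so the union bound used in those papers is unavailable. Instead, we use a linear extractor to find a short list of Cayley graphs such that every large subset of a line contains $F$ in at least one of them. (Extractors were used to obtain edges in all large sets by Wigderson and Zuckerman~\cite{WZ}.) The difficulty is that each direction can carry only one graph from the list. The key step, Lemma~\ref{stable}, lets us pass from any direction to one that carries the graph we need.

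\section{Proof of Theorem~\ref{main}}

Throughout this section, $F$ is a graph on $\{1,\dots,k\}$ with odd girth greater than $2\ell+1$. Let $q$ be a power of two and let $V=\F_q^D$. A \emph{point} is an element $x=(x_0,\dots,x_\ell)$ of $V^{\ell+1}$. Put $M=\ell D$ and, for $\alpha\in\F_q$, define
\[
\pi_\alpha(x)=(x_1-\alpha x_0,\ x_2-\alpha x_1,\ \dots,\ x_\ell-\alpha x_{\ell-1})\in\F_q^M .
\]
The fibres of $\pi_\alpha$ are the \emph{lines of direction $\alpha$}. Two points $x,y$ lie on such a line exactly when
\begin{equation}\label{step}
y-x=(c,\alpha c,\dots,\alpha^\ell c)
\end{equation}
for some $c\in V$. If $x\neq y$, we call $(x,y)$ a \emph{step} with \emph{direction} $\alpha$ and \emph{displacement} $c=y_0-x_0$. Then $c\ne0$, so the direction of a step is unique and a point of a given line is determined by its coordinate $x_0$.

Our first lemma says that, in any large set of directions, some projection of a given set is almost as large as its largest projection. It is related to the polynomial arguments of Dvir~\cite{Dv} and Guruswami, Umans and Vadhan~\cite{GUV} and to the Hilbert function bounds of Nie and Wang~\cite{NW}. The count of zeros of a determinant with multiplicity follows Guruswami and Kopparty~\cite{GK}.

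\begin{lemma}\label{stable}
Let $I$ be a nonempty set of points, let $\phi$ be any function on $I$ and put
\[
p(\alpha)=|\{(\pi_\alpha(x),\phi(x)):x\in I\}|.
\]
If $h$ is a positive integer and $P\subseteq\F_q$ has $|P|\ge2Mh$, then
\[
\max_{\alpha\in P}p(\alpha)\ge\frac12\lceil q/h\rceil^{-M}\max_{\alpha\in\F_q}p(\alpha).
\]
\end{lemma}

\begin{proof}
Let $T$ be an indeterminate. We form a matrix $E(T)$ with a row for each $x\in I$ and a column for each pair $(\mu,v)$, where $\mu$ is a monomial in $M$ variables with all exponents less than $h$ and $v$ is a value of $\phi$. The entry is $\mu(\pi_T(x))$ if $\phi(x)=v$, and zero otherwise. Thus every entry is a polynomial in $T$ of degree less than $Mh$. We claim that, for all $\alpha\in\F_q$,
\begin{equation}\label{rank}
\lceil q/h\rceil^{-M}p(\alpha)\le\operatorname{rank}E(\alpha)\le p(\alpha).
\end{equation}
The upper bound holds because the row of $x$ in $E(\alpha)$ depends only on the pair $(\pi_\alpha(x),\phi(x))$. For the lower bound, partition $\F_q^M$ into $\lceil q/h\rceil^M$ product sets, all of whose sides have size at most $h$. One of them contains the first entries of at least $\lceil q/h\rceil^{-M}p(\alpha)$ distinct pairs. By interpolation, our monomials span all functions on this product set, so the corresponding rows are linearly independent.

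Let $s\ge1$ be the rank of $E(T)$ over $\F_q(T)$, so that $s\ge\operatorname{rank}E(\alpha)$ for every $\alpha$. Choose an $s\times s$ submatrix with determinant $\Delta(T)\ne0$ and note that $\deg\Delta<sMh$. If $E(\alpha)$ has rank $s'$, then invertible row operations over $\F_q$ make $s-s'$ rows of this submatrix vanish at $T=\alpha$. Hence $(T-\alpha)^{s-s'}$ divides $\Delta$. If we had $s'<s/2$ for every $\alpha\in P$, it would follow that $\deg\Delta>|P|s/2\ge sMh$. Therefore $\operatorname{rank}E(\alpha)\ge s/2$ for some $\alpha\in P$, and~\eqref{rank} completes the proof.
\end{proof}

We turn to the quadratic condition. A \emph{quadratic map} $Q:V\to\F_q^g$ is a $g$-tuple of quadratic forms. We write $B(u,v)=Q(u+v)-Q(u)-Q(v)$ for the associated bilinear map.

\begin{lemma}\label{single}
For every quadratic map $Q:V\to\F_q^g$, there is a set $X$ of at least $q^{(\ell+1)D-3g\ell^2}$ points with the following property. If a closed walk in $X$ consists of at most $2\ell+1$ steps, and one step, with displacement $c$, has a direction used by no other step, then $Q(c)=0$.
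\end{lemma}

\begin{proof}
Classify the points by the values $Q(x_i)$ and $B(x_i,x_j)$ with $i<j$. There are $\binom{\ell+2}{2}\le3\ell^2$ such values, so the largest class $X$ has the required size. For a polynomial $f=\sum_{i=0}^\ell f_iT^i$ over $\F_q$, write $f[x]=\sum_i f_ix_i\in V$. For any two such polynomials $f$ and $\tilde f$, both $Q(f[x])$ and $B(f[x],\tilde f[x])$ are constant on $X$. Also, by~\eqref{step}, a step with direction $\alpha$ and displacement $c$ changes $f[\,\cdot\,]$ by $f(\alpha)c$.

Let $(x,y)$ be the given step and let $\alpha$ be its direction. The rest of the walk passes from $y$ to some point $z$ in at most $\ell$ steps, and then from $z$ to $x$ in at most $\ell$ steps. Choose $f$ and $\tilde f$ of degree at most $\ell$, with $f(\alpha)=\tilde f(\alpha)=1$, such that $f$ vanishes at the directions used between $z$ and $x$, and $\tilde f$ vanishes at those used between $y$ and $z$. With $u=f[x]$ and $v=\tilde f[x]$, we have
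\[
f[y]=u+c,\qquad f[z]=u,\qquad \tilde f[z]=\tilde f[y]=v+c.
\]
Comparing $x$ with $z$ gives $B(u,v)=B(u,v+c)$, so $B(u,c)=0$. Comparing $x$ with $y$ then gives $Q(u)=Q(u+c)=Q(u)+Q(c)$.
\end{proof}

We will only use steps with $Q(c)\ne0$. For a suitable $Q$, the next lemma shows that enough of them remain.

\begin{lemma}\label{quad}
Let $g,d$ be positive integers with $gd>2D$ and put $R=q^{2d}$. There is a quadratic map $Q:V\to\F_q^g$ such that, for every $s\ge1$ and all sets $Y_1,\dots,Y_s\subseteq V$ of size at least $s(2R)^s$, there are $y_i\in Y_i$ with $Q(y_i-y_j)\ne0$ whenever $i\ne j$.
\end{lemma}

\begin{proof}
Choose $Q$ uniformly at random. If $u_1,\dots,u_d,v_1,\dots,v_d$ are linearly independent, then the $d^2$ values $B(u_i,v_j)$ are independent and uniform in $\F_q^g$. Since $q^{2dD-gd^2}<1$, we may fix $Q$ so that these values are never all zero.

We claim that there are no sets $Y,Y'\subseteq V$ of size at least $R$ with $Q(y-y')=0$ for all $y\in Y$ and $y'\in Y'$. Indeed, for such sets, the identity
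\[
B(y_1-y_2,y_2'-y_1')=Q(y_1-y_1')-Q(y_1-y_2')-Q(y_2-y_1')+Q(y_2-y_2')
\]
shows that $B$ vanishes between the $\F_q$-spans of $Y-Y$ and $Y'-Y'$. Both spans have dimension at least $2d$. We could therefore choose $u_1,\dots,u_d$ in the first and $v_1,\dots,v_d$ in the second so that all $2d$ vectors are independent, a contradiction.

We now use induction on $s$, the case $s=1$ being trivial. For $j\ge2$, call $y\in Y_1$ \emph{$j$-poor} if fewer than $|Y_j|/(2R)$ elements $y'\in Y_j$ have $Q(y-y')\ne0$. Given $R$ such elements $y$, at least $|Y_j|/2\ge R$ elements $y'$ would have $Q(y-y')=0$ for all of them. By the claim, there are thus fewer than $R$ that are $j$-poor. Hence some $y_1\in Y_1$ is not $j$-poor for any $j$. Apply the induction hypothesis to the sets $\{y'\in Y_j:Q(y_1-y')\ne0\}$, each of which has size at least $s(2R)^{s-1}$.
\end{proof}

Next we build the Cayley graph that will be pulled back to the lines. It is a variant of the constructions from codes used by Alon and Kahale~\cite{AK}. It will be very small compared with the final graph, so its parameters need not be efficient.

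\begin{lemma}\label{gadget}
Let $w\ge k$ and $W=\F_2^{(2\ell+1)w}$. There is a set $S\subseteq W$ such that:
\begin{itemize}
\item[(i)] if $j\le2\ell+1$ is odd, then no $j$ elements of $S$, with repetition allowed, sum to zero;
\item[(ii)] every $A\subseteq W$ of density greater than $(2\ell+1)4^k/(2^w-1)$ contains distinct elements $a_1,\dots,a_k$ such that $a_i+a_j\in S$ if and only if $ij\in E(F)$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $W$ with $K^{2\ell+1}$, where $K=\F_{2^w}$. For nonzero $\theta\in K$, put $\gamma(\theta)=(\theta,\theta^2,\dots,\theta^{2\ell+1})$. Any $2\ell+1$ or fewer of these vectors are linearly independent over $K$. Fix a surjective $\F_2$-linear map $\tau:K\to\F_2^k$, let $e_1,\dots,e_k$ be the standard basis of $\F_2^k$ and define
\[
S=\{c\gamma(\theta):\ \theta\ne0,\ \tau(c)=e_i+e_j\text{ for some }ij\in E(F)\}.
\]
Given a sum violating (i), group its terms according to $\theta$. By independence, each group sums to zero. Applying $\tau$ to the coefficients in a group of odd size, we obtain a multiset of edges of $F$, of odd size at most $2\ell+1$, in which every degree is even. It decomposes into cycles, possibly of length two, and one of these is odd. This contradicts the assumption on $F$.

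For (ii), let $\rho$ be the density of $A$, and consider the subgroups $H_\theta=K\gamma(\theta)$ and $H_\theta^0=(\ker\tau)\gamma(\theta)$. The variance $\nu_\theta$ of the density of $A$ in a random coset of $H^0_\theta$ is the sum of $|\widehat{1_A}(\chi)|^2$ over the nontrivial characters $\chi$ that are trivial on $H_\theta^0$. Each nontrivial character has the form $y\mapsto(-1)^{\operatorname{Tr}(\xi\cdot y)}$ with $0\ne\xi\in K^{2\ell+1}$. It is trivial on $H^0_\theta$ exactly when $\xi\cdot\gamma(\theta)$ lies in the orthogonal complement of $\ker\tau$ under the trace form, a set of size $2^k$. As $\xi\cdot\gamma(\theta)$ is a nonconstant polynomial in $\theta$ of degree at most $2\ell+1$, this happens for at most $(2\ell+1)2^k$ values of $\theta$. By Parseval's identity, some $\theta\ne0$ satisfies
\[
\nu_\theta\le\frac{(2\ell+1)2^k}{2^w-1}\,\rho<2^{-k}\rho^2 .
\]
So the proportion of cosets of $H^0_\theta$ that miss $A$ is less than $2^{-k}$. Each coset of $H_\theta$ consists of $2^k$ cosets of $H_\theta^0$, so in some coset $y+H_\theta$ all of them meet $A$. Choose $a_i=y+c_i\gamma(\theta)\in A$ with $\tau(c_i)=e_i$. Since different subgroups $H_\theta$ meet only in zero, these elements are as required.
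\end{proof}

The last ingredient comes from the extractor of Trevisan~\cite{Tr}, in the form due to Raz, Reingold and Vadhan~\cite{RRV}. For sources on $N$ bits with min-entropy $2m$, it outputs $m$ bits within statistical distance $1/4$ of uniform, uses a seed of $O(\log^2N)$ bits and is $\F_2$-linear for each fixed seed. Considering only the support of the output gives the following statement.

\begin{proposition}\label{extract}
There is an absolute constant $C_0$ such that, whenever $1\le m\le N/2$, there are linear maps $\lambda_1,\dots,\lambda_J:\F_2^N\to\F_2^m$, not necessarily distinct, with $J=\lfloor\exp(C_0\log^2N)\rfloor$ and
\[
\sum_{i=1}^J|\lambda_i(Y)|\ge2^{m-1}\qquad\text{for every }Y\subseteq\F_2^N\text{ with }|Y|\ge4^m.
\]
\end{proposition}

We can now assemble the graph.

\begin{proof}[Proof of Theorem~\ref{main}]
All implied constants in this proof are absolute. Put
\[
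\beta=\frac{\log n}{\ell+1},\qquad Z=(\log\log n)^2,\qquad \eta=\left(\frac{k\ell^4Z}{\beta}\right)^{1/3}.
\]
Since $\eta\beta\le k^{1/3}(\ell\log n\log\log n)^{2/3}$, it suffices to prove the theorem with the threshold $\exp(\ell\beta+C\eta\beta)$. We may assume that $\eta$ is smaller than a suitable absolute constant. Otherwise, for large $C$, the threshold exceeds $n$ and the empty graph will do.

\medskip

{\bf Parameters.} Let $g=\lceil k/\eta\rceil$, $D=\lceil g\ell^2/\eta\rceil$ and $d=\lceil3D/g\rceil$. Then $k\le D\le4k\ell^2/\eta^2$, and so
\begin{equation}\label{Dbound}
\ell^2DZ\le4\eta\beta .
\end{equation}
Let $q$ be the least power of two with $q^{(\ell+1)D-3g\ell^2}\ge n$, and write $b=|V|=q^D=2^N$. Using $3g\ell^2\le3\eta D$ and~\eqref{Dbound}, we get
\begin{equation}\label{bbound}
\beta\le\log b\le\frac{\log n}{\ell+1-3\eta}+D\le\left(1+\frac{7\eta}{\ell}\right)\beta .
\end{equation}
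Let $J=\lfloor\exp(C_0\log^2N)\rfloor$ and recall that $M=\ell D$. Both $N$ and $M$ are $O(\log n)$, so $\log(8JM)=O(Z)$. On the other hand, $\log q\ge\beta/D\ge Z/(4\eta)$. As $\eta$ is small, it follows that $q\ge4JM$.

Put $\Lambda=4J(8JM)^M$ and $R=q^{2d}$, let $w$ and $w'$ be the least integers with
\[
2^w\ge8\ell\,4^k\Lambda\qquad\text{and}\qquad2^{w'}\ge2\Lambda k(2R)^k,
\]
and set $m=(2\ell+1)w+w'$. We have $w=O(\ell DZ)$ and $w'=O(\ell DZ+kd\log q)$. Moreover, $kd\log q\le4(k/g)\log b\le4\eta\log b$. By~\eqref{Dbound} and~\eqref{bbound}, both $m$ and $\log q$ are $O(\eta\beta)$. In particular, $m\le N/2$ and
\begin{equation}\label{threshold}
q\,b^\ell\,4^m\le\exp\left(\ell\beta+O(\eta\beta)\right).
\end{equation}

\medskip

{\bf The graph.} Take $Q$ from Lemma~\ref{quad}, the set $X$ from Lemma~\ref{single} and $S\subseteq W$ from Lemma~\ref{gadget}. By the choice of $q$, we may pass to a subset and assume that $|X|=n$. Identify the additive group of $V$ with $\F_2^N$, and $\F_2^m$ with $W\times\F_2^{w'}$. Let $\lambda_1,\dots,\lambda_J$ be given by Proposition~\ref{extract}, and let $\kappa_i:V\to W$ be the first component of $\lambda_i$. Finally, partition $\F_q$ into sets $P_1,\dots,P_J$, each of size at least $q/(2J)$.

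The graph $G$ has vertex set $X$. Two points are adjacent if they form a step whose direction $\alpha$ and displacement $c$ satisfy
\[
Q(c)\ne0\qquad\text{and}\qquad\kappa_i(c)\in S,\quad\text{where }\alpha\in P_i .
\]
This relation is symmetric because the characteristic is two.

\medskip

{\bf Short odd cycles.} Suppose that $G$ has an odd cycle of length at most $2\ell+1$. By Lemma~\ref{single}, every direction on the cycle occurs at least twice, so there are at most $\ell$ different directions. Let $c_\alpha$ be the sum of the displacements of the steps with direction $\alpha$. Since the cycle closes up, \eqref{step} gives $\sum_\alpha\alpha^jc_\alpha=0$ for $0\le j\le\ell$. This is a Vandermonde system, so every $c_\alpha$ is zero. Some direction $\alpha$, say $\alpha\in P_i$, occurs an odd number of times. Then $0=\kappa_i(c_\alpha)$ is a sum of an odd number, at most $2\ell+1$, of elements of $S$. This contradicts Lemma~\ref{gadget}(i).

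\medskip

{\bf Copies of $F$.} By~\eqref{threshold}, it remains to find an induced copy of $F$ in any set of more than $qb^\ell4^m$ vertices. As long as some line contains at least one but fewer than $4^m$ points of the set, delete these points. There are $qb^\ell$ lines and each is treated at most once, so we end with a nonempty set $I$. Every line that meets $I$ contains at least $4^m$ of its points.

Choose $\alpha^*\in\F_q$ to maximize $|\pi_\alpha(I)|$, the number of lines of direction $\alpha$ that meet $I$, and denote the maximum by $L$. For $1\le i\le J$, put
\[
p_i(\alpha)=|\{(\pi_\alpha(x),\lambda_i(x_0)):x\in I\}|.
\]
On each of the $L$ lines of direction $\alpha^*$ that meet $I$, the coordinate $x_0$ takes at least $4^m$ values on $I$. Summing Proposition~\ref{extract} over these lines gives $\sum_ip_i(\alpha^*)\ge2^{m-1}L$. Fix $i$ with $p_i(\alpha^*)\ge2^{m-1}L/J$.

The direction $\alpha^*$ need not belong to $P_i$, so we apply Lemma~\ref{stable} with $P=P_i$, $\phi(x)=\lambda_i(x_0)$ and $h=\lfloor q/(4JM)\rfloor$. Here $h\ge1$, $|P_i|\ge2Mh$ and $\lceil q/h\rceil\le8JM$. We obtain $\alpha\in P_i$ with
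\[
p_i(\alpha)\ge\frac{2^{m-1}L}{2J(8JM)^M}=\frac{2^mL}{\Lambda}.
\]
At most $L$ lines of direction $\alpha$ meet $I$. Hence, for one of them, the set $Y\subseteq V$ of coordinates $x_0$ of its points in $I$ satisfies $|\lambda_i(Y)|\ge2^m/\Lambda$.

Let $A$ be the set of those $a\in W$ that occur as the first component of at least $2^{w'}/(2\Lambda)$ elements of $\lambda_i(Y)$. The remaining values of $a$ account for at most $2^m/(2\Lambda)$ elements, so $A$ has density at least
\[
\frac1{2\Lambda}>\frac{(2\ell+1)4^k}{2^w-1}.
\]
Take $a_1,\dots,a_k\in A$ as in Lemma~\ref{gadget}(ii). The sets $Y_j=\{y\in Y:\kappa_i(y)=a_j\}$ are disjoint and have size at least $2^{w'}/(2\Lambda)\ge k(2R)^k$. By Lemma~\ref{quad}, there are $y_j\in Y_j$ with $Q(y_j-y_{j'})\ne0$ for all $j\ne j'$. The corresponding $k$ points of $I$ lie on a line of direction $\alpha\in P_i$. Two of them are adjacent exactly when $\kappa_i(y_j-y_{j'})=a_j+a_{j'}$ belongs to $S$, that is, exactly when $jj'\in E(F)$. They therefore induce a copy of $F$.
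\end{proof}

\section{Proofs of Theorems~\ref{rogers} and~\ref{ramsey}}

Both results follow by comparing Theorem~\ref{main} with~\eqref{upper}.

\begin{proof}[Proof of Theorem~\ref{rogers}]
Theorem~\ref{main} gives $f_{F,C_{2\ell+1}}(n)\le n^{\ell/(\ell+1)+o(1)}$. By~\eqref{upper}, every $C_{2\ell+1}$-free graph on $n$ vertices has an independent set of order $\Omega(n^{\ell/(\ell+1)})$. Since $F$ has an edge, this gives the matching lower bound.

In any $r$-colouring of the graph from Theorem~\ref{main}, some colour class has at least $n/r$ vertices. This exceeds the threshold in that theorem for a suitable $n=r^{\ell+1+o(1)}$. Conversely, repeatedly removing a largest independent set shows that a $C_{2\ell+1}$-free graph on $n$ vertices has a proper colouring with $O(n^{1/(\ell+1)})$ colours. A proper colouring has no monochromatic $F$, so $\Omega(r^{\ell+1})$ vertices are needed.
\end{proof}

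\begin{proof}[Proof of Theorem~\ref{ramsey}]
Put $u=(\ell\log t\log\log t)^{2/3}$, $C'=9C$ and $n=\lfloor t^{1+1/\ell}e^{-C'u}\rfloor$. We must show that $r(C_{2\ell+1},t)>n$. This is clear if $n<16$, since $r(C_{2\ell+1},t)\ge t$. Otherwise, apply Theorem~\ref{main} with $F=K_2$. As $n\le t^2$, we have $2^{1/3}(\ell\log n\log\log n)^{2/3}\le4u$. The resulting graph therefore has independence number at most
\[
n^{\ell/(\ell+1)}e^{4Cu}\le t\,e^{-C'u/2+4Cu}<t,
\]
as required. If $\ell^5=o(\log t/(\log\log t)^2)$, then both $u$ and $\log\ell$ are $o((\log t)/\ell)$, so the last assertion follows from~\eqref{upper}.
\end{proof}

\section{Concluding remarks}

$\bullet$ The conjecture of~\cite{CMMV} on bipartite graphs of large girth is neither used nor settled here. Our geometry has quadrilaterals in every pair of directions, and these are harmless only because of the parity argument based on Lemma~\ref{gadget}(i). For the same reason, we obtain nothing for even cycles, and in particular nothing for $r(C_4,t)$.

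\medskip

$\bullet$ We have determined exponents, but not orders of magnitude. The error term in Theorem~\ref{main} balances the losses in Lemmas~\ref{stable}, \ref{single} and~\ref{quad}, and for the triangle it is far weaker than Kim's bound~\cite{Ki}. We do not know whether $r(C_5,t)\ge t^{3/2}/(\log t)^{O(1)}$. It would also be interesting to decide whether the asymptotic formula in Theorem~\ref{ramsey} holds for all $\ell=o(\log t/\log\log t)$, the range in which the factor $\ell$ in~\eqref{upper} is negligible.

\medskip

$\bullet$ If $F$ contains $C_{2\ell+1}$, then $f_{F,C_{2\ell+1}}(n)=n$. Among graphs $F$ with an edge, Theorem~\ref{rogers} therefore leaves open only those that are $C_{2\ell+1}$-free but contain a shorter odd cycle. The first such case is $f_{K_3,C_5}(n)$.

\end{document}
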